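\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Sym}{Sym}

\title[The Pythagoras number of ternary forms]{The Pythagoras number of ternary forms of degree $2d$ is $d+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $d\geq 2$, a real ternary form of degree $2d$ that is a sum of squares is a sum of $d+1$ squares. By a theorem of Scheiderer this bound is optimal, so the Pythagoras number of ternary forms is now determined in all degrees. The case $d=2$ goes back to Hilbert, and the result was known for $d\leq 6$. We also find the exact Pythagoras number of symmetric matrices of ternary forms, of any size and degrees. The proof rests on the general hyperplane sections of certain self-dual modules, which generalize the three middle components of an artinian Gorenstein algebra.
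\end{abstract}

\maketitle

\section{Introduction}

A classical problem in real algebraic geometry asks how many squares are needed to write a given sum of squares of polynomials. The \emph{Pythagoras number} $p(n,2d)$ is the least integer $p$ such that every sum of squares of real forms of degree $d$ in $n$ variables is a sum of $p$ such squares. It is elementary that $p(n,2)=n$ and $p(2,2d)=2$. Outside of these two families very few values are known, and most of the literature is concerned with upper and lower bounds (see, for instance, \cite{BDS,BPSV,BSSV,CDLR,CLR,Sch}).

The first nontrivial value is due to Hilbert \cite{Hi}, who proved in 1888 that every nonnegative ternary quartic is a sum of three squares. Choi, Dai, Lam and Reznick \cite{CDLR} showed that $p(3,2d)$ is unbounded as $d$ grows, and Choi, Lam and Reznick \cite{CLR} began the systematic study of the numbers $p(n,2d)$. Leep obtained the upper bound $p(3,2d)\leq d+2$ (see \cite{Sch}), which also follows from the theorem of Blekherman, Plaumann, Sinn and Vinzant \cite{BPSV} on varieties of minimal degree. Scheiderer \cite{Sch} then proved that $p(3,2d)\geq d+1$, leaving two possibilities in each degree, and he showed that $p(3,6)=4$. More recently, Blekherman, Dunbar and Sinn \cite{BDS} used Diesel's description of the families of Gorenstein algebras of codimension 3 to prove that $p(3,2d)=d+1$ for $d=4,5,6$. To our knowledge, the problem remained open for every $d\geq 7$.

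Here we show that $p(3,2d)=d+1$ for all $d\geq 2$ (Theorem \ref{ternary}). As in \cite{BDS,Sch}, a failure of this equality would produce an artinian Gorenstein algebra of socle degree $2d$ with special properties. To exclude it, we adapt the idea with which Migliore and Zanello \cite{MZ} proved that $(1,12,11,12,1)$ is not a Gorenstein $h$-vector. One cuts by a general linear form, uses symmetry to control the Hilbert function of the section, and shows that extremal growth of that function forces a base locus which the hypotheses forbid. In our situation, this leaves two possibilities for the middle entry of the Hilbert function of the section. If it is at least 2, the known bound for scrolls gives a contradiction. If it is 1, we are led to a smaller instance of the same problem, provided that the problem is posed for arbitrary linear systems. We therefore prove a more general statement (Theorem \ref{net}): if $E,W,V$ are spaces of real polynomials with $\dim E=3$, $\dim W\geq 2$ and $EW\subseteq V$, then every sum of squares of elements of $V$ is a sum of $\dim V-\dim W$ squares. One case escapes the induction, and we treat it by a signature computation over the quaternions.

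The same theorem applies to matrices. It was shown in \cite{BPSV} that a positive semidefinite $m\times m$ matrix of binary forms can be written as $G^TG$, where $G$ has $m+1$ rows. We determine the corresponding number for those matrices of ternary forms that admit such a factorization (Theorem \ref{matrix}). For $m\times m$ matrices with entries of degree $2d$ it is exactly $m(d+1)$, unless $m=d=1$.

We work over $\RR$. By the Tarski--Seidenberg principle, Theorems \ref{ternary} and \ref{matrix} then hold over every real closed field.

\section{Preliminary facts}

We begin with the notation and the general tools that we will use. Let $S$ be a commutative $\RR$-algebra that is a domain, and in which a sum of squares is zero only if all of its terms are zero. The main example is a polynomial ring. A subscript $\CC$ denotes complexification. Since $-1$ is not a square in the fraction field of $S$, the ring $S_\CC$ is also a domain. For subspaces $E,W\subseteq S$, we denote by $EW$ the span of the products $xw$, with $x\in E$ and $w\in W$.

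\begin{definition}
A \emph{triple} $T=(E,W,V)$ consists of finite-dimensional subspaces of $S$ such that $EW\subseteq V$ and $\dim E\in\{2,3\}$. We set
\[
\delta(T)=\dim V-\dim W,
\]
and we let $Q=Q(T)$ be the quotient of $\Sym^2V$ by the span of the elements
\begin{equation}\label{minors}
(xw)\cdot(yw')-(yw)\cdot(xw'),\qquad x,y\in E,\quad w,w'\in W.
\end{equation}
Here a dot denotes the product in $\Sym^2V$ or in $Q$, and we write $v^2=v\cdot v$. Let $\Sigma_k\subseteq Q$ be the set of sums of $k$ squares of elements of $V$, and let $\Sigma=\bigcup_k\Sigma_k$. We denote by $p(T)$ the least $k$ such that $\Sigma_k=\Sigma$.
\end{definition}

Multiplication induces a linear map $Q\to S$. Hence every sum of squares of elements of $V$, computed in $S$, is a sum of $p(T)$ such squares. Similarly, if $T_1=(E_1,W_1,V_1)$ is a triple contained in $T$ componentwise, there is a natural map $Q(T_1)\to Q(T)$. Thus a sum of squares of elements of $V_1$ is a sum of $p(T_1)$ squares in $Q(T)$.

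A \emph{point} of $T$ is a nonzero linear functional $\xi$ on $V_\CC$ such that $\xi(HW_\CC)=0$ for some hyperplane $H\subset E_\CC$. Equivalently, the bilinear form $(x,w)\mapsto\xi(xw)$ has rank at most 1. In this case $v\cdot v'\mapsto\xi(v)\xi(v')$ vanishes on (\ref{minors}), so it defines a nonzero linear map $\xi^2:Q\to\CC$. A \emph{base point} of a subspace $U\subseteq V$ is a point $\xi$ with $\xi(U)=0$.

The first lemma is the usual completion of squares.

\begin{lemma}\label{complete}
Let $V_1\subseteq V$ be a subspace of codimension $c$. Every sum of squares in $\Sym^2V$ is a sum of $c$ squares plus a sum of squares of elements of $V_1$. In particular, a sum of squares of elements of a subspace $U$ is a sum of $\dim U$ squares, and
\[
p(E,W,V)\leq p(E,W,EW)+\dim V/EW.
\]
\end{lemma}

\begin{proof}
The element $q_1^2+\dots+q_r^2$ does not change when we apply an orthogonal matrix to $(q_1,\dots,q_r)$. The kernel of the map $\RR^r\to V/V_1$ given by the $q_i$ has codimension at most $c$. It suffices to extend an orthonormal basis of this kernel to one of $\RR^r$.
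\end{proof}

The next two facts are due to Hopf and to Kronecker. We include their short proofs.

\begin{lemma}\label{HK}
\begin{itemize}
\item[(i)] {\em (Hopf)} If $H$ and $K$ are nonzero finite-dimensional complex subspaces of $S_\CC$, then $\dim HK\geq\dim H+\dim K-1$.
\item[(ii)] {\em (Kronecker)} Let $\ell,y:A_0\to A_1$ be linear maps of finite-dimensional real vector spaces, and assume that $\ell$ has the largest rank among the linear combinations of $\ell$ and $y$. Then there is a subspace $N\subseteq A_0$ with $\ker\ell\subseteq N$ and $yN\subseteq\ell N$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The projectivized kernel of $H\otimes K\to HK$ does not meet the Segre variety, which has dimension $\dim H+\dim K-2$.

(ii) Let $N$ be the span of the coefficients of all $u(t)=\sum u_it^i\in A_0[t]$ such that $(\ell-ty)u(t)=0$. Since $yu_i=\ell u_{i+1}$, we have $yN\subseteq\ell N$. These $u(t)$ form a direct summand of the $\RR[t]$-module $A_0[t]$, whose rank is $\dim\ker\ell$ by hypothesis. Hence their constant terms fill $\ker\ell$.
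\end{proof}

The following lemma describes what happens when $k$ squares do not suffice. This type of argument originates with Hilbert \cite{Hi}, and versions of it are used in \cite{BDS,BPSV,Sch}. The second order condition in part (ii) is familiar from the study of low-rank optimization \cite{BSVZ,LYP}.

\begin{lemma}\label{boundary}
Let $T$ be a triple. Assume that $\Sigma_k$ has nonempty interior in $Q$, and that $\Sigma_k\neq\Sigma$. Then there exist $q_1,\dots,q_k\in V$ and a nonzero linear functional $\mu:Q\to\RR$ with the following properties, where $f=\sum q_i^2$ and $U=\langle q_1,\dots,q_k\rangle$.
\begin{itemize}
\item[(i)] $U\cdot V=\ker\mu$, and $\mu(v^2)$ takes both positive and negative values for $v\in V$.
\item[(ii)] If $r_i,v_i\in V$ satisfy $\sum_{i=1}^kr_i^2=f$ and $\sum_{i=1}^kr_i\cdot v_i=0$ in $Q$, then $\sum_{i=1}^k\mu(v_i^2)\geq0$.
\item[(iii)] $f\notin\Sigma_{k-1}$. In particular, $\dim U=k$.
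\item[(iv)] $U$ has no base points.
\end{itemize}
\end{lemma}

\begin{proof}
We use these standard facts on semialgebraic sets (see \cite{BCR}, Chapters 2 and 9). The boundary of a semialgebraic subset of a vector space has codimension at least 1. A semialgebraic set of codimension at least 2 does not disconnect a convex open set. A semialgebraic surjection has a semialgebraic section. Finally, semialgebraic sets and maps are smooth outside of a subset of smaller dimension.

Define $\varphi:V^k\to Q$ by $\varphi(r)=\sum r_i^2$. This map is homogeneous, and by mapping to $S$ we see that it vanishes only at $0$. Hence it is proper, and its image $\Sigma_k$ is closed and semialgebraic. Let $\Omega$ be the interior of the convex cone $\Sigma$. It is dense in $\Sigma$, so the open set $\Omega\setminus\Sigma_k$ is nonempty.

Let $Z=\Omega\cap\partial\Sigma_k$. Then $\Omega\setminus Z$ is the disjoint union of $\Omega\setminus\Sigma_k$ and the interior of $\Sigma_k$, so $Z$ has codimension exactly 1. Choose a semialgebraic section $\sigma:Z\to V^k$ of $\varphi$. There is a point $f\in Z$ with an open neighborhood $O\subseteq\Omega$ such that $Z\cap O$ is the zero set of a smooth function $\psi$ without critical points, the sets $\{\psi>0\}$ and $\{\psi<0\}$ are connected, and $\sigma$ is smooth on $Z\cap O$. Since $f$ is a boundary point of $\Sigma_k$, one of these two connected sets meets $\Omega\setminus\Sigma_k$, and is therefore contained in it. After changing sign, we may assume that $\psi\geq0$ on $\Sigma_k\cap O$. Set $\mu=d\psi_f$ and $q=\sigma(f)$.

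(i) The image of $d\varphi_q$ is $U\cdot V$. It lies in $\ker\mu$, because $\psi\circ\varphi$ has a local minimum at $q$. It contains the tangent space $T_fZ=\ker\mu$, because $\varphi\circ\sigma$ is the identity. In particular $\mu(f)=0$. Since $f$ is interior to $\Sigma$, the functional $\mu$ takes both signs on $\Sigma$, and hence on squares.

(ii) We have $\varphi(r+tv)=f+t^2\sum v_i^2$, and $\psi$ is nonnegative at this point for all small $t$.

(iii) Otherwise we could take $r_k=0$, $v_1=\dots=v_{k-1}=0$ and any $v_k$ in (ii), contradicting (i). The second assertion follows from Lemma \ref{complete}.

(iv) If $\xi$ were a base point of $U$, then $\xi^2$ would vanish on $U\cdot V=\ker\mu$, so it would be a nonzero complex multiple of $\mu$. The quadratic form $\mu(v^2)$ would then have rank 1, again contradicting (i).
\end{proof}

Finally, we attach a graded module to each nonzero linear functional $\mu$ on $Q$. Consider the symmetric bilinear form $B(v,v')=\mu(v\cdot v')$ on $V$. Let $V'$ be its radical, let $W'=\{w\in W\mid Ew\subseteq V'\}$, and set
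\[
A_0=W/W',\qquad A_1=V/V',\qquad A_2=A_0^*.
\]
Then $A_1\neq0$, and $B$ is nondegenerate on $A_1$. The elements of $E$ map $A_0$ to $A_1$, and no nonzero element of $A_0$, or of $(A_0)_\CC$, is annihilated by all of $E$. By (\ref{minors}),
\begin{equation}\label{swap}
B(xa,ya')=B(ya,xa')\qquad\text{for all } x,y\in E \text{ and } a,a'\in A_0.
\end{equation}
If we let $x\in E$ send $v\in A_1$ to the functional $a\mapsto B(v,xa)$, then (\ref{swap}) says that $A=A_0\oplus A_1\oplus A_2$ is a module over the symmetric algebra of $E$. It is self-dual, and we write its $h$-vector as $(h_0,h_1,h_0)$. For example, let $R=\RR[x,y,z]$ and $T=(R_1,R_{d-1},R_d)$, and let $\mu$ come from a functional on $R_{2d}$. Then $A$ consists of the components of degrees $d-1$, $d$ and $d+1$ of the artinian Gorenstein algebra defined by that functional.

\section{Main Results}

We first determine which hyperplane sections of $A$ are possible in the absence of base points. This is the step modeled on \cite{MZ}. Since $A$ is a module and not an algebra, we give direct arguments where \cite{MZ} invokes the theorems of Macaulay and Gotzmann. The commuting operators in Case 2 are those of the flat extension theorem for moment matrices (see \cite{LM}).

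\begin{proposition}\label{section}
Let $T$ be a triple and $\mu$ a nonzero functional on $Q$ such that $V'$ has no base points. Let $0\neq\ell\in E$, and set $b=\dim A_1/\ell A_0$. Then $\dim E=3$, and either $b\geq2$, or else $b=1$ and $h_1=h_0+1$.
\end{proposition}

\begin{proof}
The maps $\ell:A_0\to A_1$ and $\ell:A_1\to A_2$ are transposes of each other, so they have the same rank, say $\rho$. The Hilbert functions of $A$, $\ell A$ and $A/\ell A$ are therefore the three rows of the diagram

\begin{center}
\begin{tabular}{ccc}
$h_0$ & $h_1$ & $h_0$ \\
 & $\rho$ & $\rho$ \\ \hline
$h_0$ & $b$ & $b'$
\end{tabular}
\end{center}

\noindent Thus $h_1-h_0=b-b'$, and $b'$ is the dimension of the kernel of $\ell$ on $A_0$.

\medskip

\noindent{\em Claim:} $\dim E_\CC u\geq2$ for every nonzero $u\in(A_0)_\CC$.

We know that $E_\CC u\neq0$. Suppose that $u$ is annihilated by a hyperplane $H\subset E_\CC$, and choose $x$ with $xu\neq0$. Then $\xi=B(xu,\,\cdot\,)$ is a nonzero functional on $V_\CC$ that vanishes on $V'$. For $y\in H$ and $w\in W_\CC$, equation (\ref{swap}) gives $\xi(yw)=B(yu,xw)=0$. Hence $\xi$ is a base point of $V'$, a contradiction.

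\medskip

Now suppose that $b\leq1$. If $u\in A_0$ and $\ell u=0$, then $B(xu,\ell a)=B(\ell u,xa)=0$ for all $x$ and $a$. So $Eu$ lies in $(\ell A_0)^\perp$, which has dimension $b$, and the Claim gives $u=0$. Thus $b'=0$.

\medskip

\noindent\underline{Case 1}: $b=1$. Then the diagram gives $h_1=h_0+1$.

\medskip

\noindent\underline{Case 2}: $b=0$. Then $\ell:A_0\to A_1$ is bijective, so $A_0\neq0$ and the form $\langle a,a'\rangle=B(\ell a,\ell a')$ is nondegenerate. For $x\in E$, let $\theta_x=\ell^{-1}x$, an endomorphism of $A_0$. By (\ref{swap}) each $\theta_x$ is self-adjoint, and
\[
\langle\theta_y\theta_xa,a'\rangle=\langle\theta_xa,\theta_ya'\rangle=B(xa,ya')
\]
is symmetric in $x$ and $y$. Hence the $\theta_x$ commute, and they have a common eigenvector $u\in(A_0)_\CC$. Then $E_\CC u$ is spanned by $\ell u$, which contradicts the Claim. So this case does not occur.

\medskip

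In particular, $b\geq1$. If $\dim E=2$, then $\ell$ spans a hyperplane of $E_\CC$, and any nonzero functional on $A_1/\ell A_0$ gives a base point of $V'$. Therefore $\dim E=3$.
\end{proof}

As a first application, we verify the hypothesis of Lemma \ref{boundary} in the two situations where we need it.

\begin{lemma}\label{interior}
Let $T=(E,W,V)$ be a triple, and let $\delta=\delta(T)$. Assume either that $\dim E=2$ and $k=\delta+1$, or that $\dim E=3$, $\dim W\geq2$ and $k=\delta$. Then $\Sigma_k$ has nonempty interior in $Q$.
\end{lemma}

\begin{proof}
The points of $T$ form a closed subset $X$ of the projective space of $V_\CC^*$. We first show that $\dim X\leq k-1$. Let $n=\dim W$. The points that correspond to a given hyperplane $H\subset E_\CC$ form a linear space of dimension $\dim V-\dim HW_\CC-1$. If $\dim E=2$, this dimension is $\delta-1$ and $H$ varies in $\PP^1$, so $\dim X\leq\delta$.

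Let $\dim E=3$. By Lemma \ref{HK}, (i), we have $\dim HW_\CC\geq n+1$ for every $H$, and $\dim E_\CC W_\CC\geq n+2$. Suppose that $\dim HW_\CC=n+1$ for every $H$. Choose a basis $x,y,z$ of $E$, and let
\[
J=zW_\CC\cap(xW_\CC+yW_\CC).
\]
Then $\dim J\leq n-1$. On the other hand, for every $\lambda\in\CC$ the subspace $zW_\CC\cap(y-\lambda x)W_\CC$ of $J$ has dimension $n-1$, so it equals $J$. Since $n\geq2$, we can choose $0\neq g\in J$, and then $g/(y-\lambda x)\in W_\CC$ for all $\lambda$. These elements are linearly independent, because $y/x$ is transcendental over $\CC$. This contradiction shows that $\dim HW_\CC\geq n+2$ for some $H$, and hence for all $H$ outside of a proper closed subset of $\PP^2$. Therefore
\[
\dim X\leq\max\{2+(\delta-3),\ 1+(\delta-2)\}=\delta-1.
\]

Now fix $0\neq\ell\in E$, and let $U$ be spanned by $k$ general elements $q_1,\dots,q_k$ of $V$. Since $V^k$ is Zariski dense in $V_\CC^k$ and $\dim X\leq k-1$, the space $U$ has no base points. Since $k\geq\delta$, we also have $U+\ell W=V$. If a nonzero functional $\mu$ vanished on $U\cdot V$, then $V'$ would contain $U$. So $V'$ would have no base points and $A_1=\ell A_0$, contradicting Proposition \ref{section}. Hence $U\cdot V=Q$, and the map $r\mapsto\sum r_i^2$ is a submersion at $(q_1,\dots,q_k)$.
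\end{proof}

When $\dim E=2$, the quadrics (\ref{minors}) define a rational normal scroll, and the following bound is a case of the main theorem of \cite{BPSV}. We record it in the form that we will use.

\begin{corollary}\label{pencil}
If $\dim E=2$, then $p(T)\leq\delta(T)+1$.
\end{corollary}

\begin{proof}
Otherwise Lemmas \ref{interior} and \ref{boundary} give a nonzero functional $\mu$ such that $V'$ contains a subspace $U$ without base points. Proposition \ref{section} shows that this is impossible.
\end{proof}

Our goal is to save one square when $\dim E=3$. The case that cannot be handled by induction requires a positivity criterion. Given a basis $x_1,x_2,x_3$ of $E$ and an element $\mathbf a=(a_1,a_2,a_3)$ of $W^3$ or of $A_0^3$, we write
\[
\mathbf x\times\mathbf a=(x_2a_3-x_3a_2,\ x_3a_1-x_1a_3,\ x_1a_2-x_2a_1).
\]
We denote by $\beta$ the nondegenerate form $B\oplus B\oplus B$ on $A_1^3$.

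\begin{proposition}\label{positive}
Assume that $\dim E=3$, $A_1=EA_0$ and $h_1=h_0+1$. If $\beta$ is positive semidefinite on $C=\{\mathbf x\times\mathbf a\mid\mathbf a\in A_0^3\}$, then $B$ is positive semidefinite.
\end{proposition}

\begin{proof}
For $a,a'\in A_0$, let $\gamma_{rs}(a,a')=B(x_ra,x_sa')$. By (\ref{swap}), this expression is symmetric in $r,s$ and in $a,a'$. Set $\gamma=\gamma_{11}+\gamma_{22}+\gamma_{33}$. If $e_1,e_2,e_3$ is the standard basis of $\RR^3$, then
\begin{equation}\label{cross}
\beta(\mathbf x\times ae_r,\ \mathbf x\times a'e_s)=
\begin{cases}
\gamma(a,a')-\gamma_{rr}(a,a') & \text{if } r=s,\\
-\gamma_{rs}(a,a') & \text{if } r\neq s.
\end{cases}
\end{equation}

\medskip

\noindent{\em Claim 1:} $\gamma$ is positive definite on $A_0$.

By (\ref{cross}), $2\gamma(a,a')=\sum_r\beta(\mathbf x\times ae_r,\mathbf x\times a'e_r)$, so $\gamma(a,a)\geq0$. Suppose that $\gamma(a,a)=0$. Then each $\mathbf x\times ae_r$ is isotropic. Since $\beta$ is semidefinite on $C$, these vectors are orthogonal to all of $C$. It follows first that $\gamma(a,\,\cdot\,)=0$, and then, by (\ref{cross}), that $\gamma_{rs}(a,\,\cdot\,)=0$ for all $r,s$. Thus $Ea$ is orthogonal to $EA_0=A_1$. So $Ea=0$, and $a=0$.

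\medskip

Let $D=\{(x_1a,x_2a,x_3a)\mid a\in A_0\}$. By Claim 1, $\beta$ is positive definite on $D$. Since $\gamma_{rs}=\gamma_{sr}$, the spaces $C$ and $D$ are orthogonal. Therefore $\beta$ is positive semidefinite on $C+D$.

\medskip

\noindent{\em Claim 2:} $C+D$ has codimension at most 2 in $A_1^3$.

Let $\HH$ be the quaternions, with orthonormal basis $1,i_1,i_2,i_3$, where $i_1i_2=i_3$. Give $A_1\otimes\HH$ the tensor product of $B$ and the Euclidean form; this form is nondegenerate. Define
\[
\Phi:A_0\otimes\HH\to A_1\otimes\HH,\qquad \Phi(a\otimes t)=\sum_{r=1}^3x_ra\otimes i_rt.
\]
For $r\neq s$ we have $\langle i_rt,i_st'\rangle+\langle i_st,i_rt'\rangle=0$. Hence the product of $\Phi(a\otimes t)$ and $\Phi(a'\otimes t')$ is $\gamma(a,a')\langle t,t'\rangle$, and $\Phi$ is injective by Claim 1. The orthogonal complement $K$ of the image of $\Phi$ therefore has real dimension $4(h_1-h_0)=4$. Right multiplication by a unit quaternion is an isometry that preserves the image of $\Phi$, so it preserves $K$.

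Identify $A_1^3$ with the subspace $A_1\otimes\langle i_1,i_2,i_3\rangle$ of purely imaginary elements. The element $\Phi(a_0\otimes1+\sum a_r\otimes i_r)$ has real part $-\sum x_ra_r$, and imaginary part
\[
(x_1a_0,x_2a_0,x_3a_0)+\mathbf x\times\mathbf a.
\]
Thus the orthogonal complement of $C+D$ in $A_1^3$ is $K\cap A_1^3$, which is the kernel of the real part map $\mathrm{Re}:K\to A_1$.

Suppose that this kernel has dimension at least 3, so that $\dim\mathrm{Re}(K)\leq1$. Since $K$ is stable under right multiplication by the $i_r$, all four components of an element of $K$ lie in $\mathrm{Re}(K)$. Hence $K=v\otimes\HH$ for some nonzero $v\in A_1$. In particular, $v\otimes1$ is orthogonal to the image of $\Phi$. This says that $v$ is orthogonal to $EA_0=A_1$, a contradiction.

\medskip

Finally, if $B(v,v)<0$ for some $v\in A_1$, then $\beta$ is negative definite on the 3-dimensional space $(\RR v)^3$. By Claim 2 this space contains a nonzero element of $C+D$, which is impossible.
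\end{proof}

We can now prove the general upper bound.

\begin{theorem}\label{net}
Let $T=(E,W,V)$ be a triple with $\dim E=3$ and $\dim W\geq2$. Then $p(T)\leq\delta(T)$. In particular, in the ring $S$, every sum of squares of elements of $V$ is a sum of $\dim V-\dim W$ squares of elements of $V$.
\end{theorem}

\begin{proof}
We use induction on $\dim W$. By Lemma \ref{complete}, we may assume that $V=EW$. Let $k=\delta(T)$, and suppose that $\Sigma_k\neq\Sigma$. By Lemma \ref{interior}, we can choose $q_1,\dots,q_k$, $f$, $U$ and $\mu$ as in Lemma \ref{boundary}. Let $V'$, $W'$ and $A$ be associated to $\mu$. Then $U\subseteq V'$, so $V'$ has no base points. Also $EA_0=A_1\neq0$, so $\dim W'<\dim W$.

Choose $\ell\in E$ so that $\ell:A_0\to A_1$ has the largest possible rank, and let $b=\dim A_1/\ell A_0$.

\medskip

\noindent{\em Claim:} $b=1$ and $\dim V'-\dim W'=k-1$.

Choose $y\in E$ independent of $\ell$, and let $N\subseteq A_0$ be given by Lemma \ref{HK}, (ii). Let $W_1\subseteq W$ and $V_1\subseteq V$ be the preimages of $N$ and $\ell N$. Then $T_1=(\langle\ell,y\rangle,W_1,V_1)$ is a triple, and $U\subseteq V'\subseteq V_1$. Since $N$ contains the kernel of $\ell$, the map $\ell:A_0/N\to A_1/\ell N$ is injective, and its cokernel has dimension $b$. Hence $\delta(T_1)=k-b$. By Corollary \ref{pencil}, $f$ is a sum of $k-b+1$ squares, so Lemma \ref{boundary}, (iii) gives $b\leq1$. Now Proposition \ref{section} shows that $b=1$ and $h_1=h_0+1$, which proves the Claim.

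\medskip

\noindent\underline{Case 1}: $\dim W'=0$. Then $\dim V'=k-1$. This is impossible, since $V'$ contains $U$ and $\dim U=k$.

\medskip

\noindent\underline{Case 2}: $\dim W'\geq2$. (This case does not arise when $\dim W=2$.) The inductive hypothesis applies to the triple $(E,W',V')$. Hence $f$ is a sum of $k-1$ squares, contradicting Lemma \ref{boundary}, (iii).

\medskip

\noindent\underline{Case 3}: $\dim W'=1$. Let $c$ span $W'$. Now $\dim V'=k$, so $U=V'$, and $U$ contains the 3-dimensional space $Ec$. Give $U$ the inner product for which $q_1,\dots,q_k$ is orthonormal, and choose an orthonormal basis $r_1,\dots,r_k$ whose first three elements span $Ec$. Then $f=\sum r_i^2$, and $r_i=x_ic$ for $i=1,2,3$, where $x_1,x_2,x_3$ is a basis of $E$.

For $\mathbf a\in W^3$, set $(v_1,v_2,v_3)=\mathbf x\times\mathbf a$, and set $v_i=0$ for $i>3$. Then $\sum r_i\cdot v_i$ is the sum of
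\[
(x_1c)\cdot(x_2a_3)-(x_2c)\cdot(x_1a_3)
\]
and of the two expressions obtained from it by permuting the indices cyclically. By (\ref{minors}), it is zero in $Q$. So Lemma \ref{boundary}, (ii) shows that $\beta(\mathbf x\times\mathbf a,\mathbf x\times\mathbf a)\geq0$ for all $\mathbf a$. By Proposition \ref{positive}, $B$ is positive semidefinite. This contradicts Lemma \ref{boundary}, (i), and the theorem follows.
\end{proof}

Recall that Scheiderer \cite{Sch} proved the inequality $p(3,2d)\geq d+1$; it is also the case $m=1$ of the lower bound in Theorem \ref{matrix} below. We thus obtain the value of the Pythagoras number in every degree.

\begin{theorem}\label{ternary}
For every $d\geq2$, we have $p(3,2d)=d+1$.
\end{theorem}

\begin{proof}
Let $R=\RR[x,y,z]$, and apply Theorem \ref{net} to $(R_1,R_{d-1},R_d)$. Here $\dim R_{d-1}\geq3$, and $\dim R_d-\dim R_{d-1}=d+1$.
\end{proof}

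\begin{remark}
The assumption $\dim W\geq2$ cannot be omitted from Theorem \ref{net}, because $x^2+y^2+z^2$ is not a sum of two squares. This same form, multiplied by $c^2$, is what appears in Case 3 of the proof.
\end{remark}

We next consider matrices. Fix integers $d_1,\dots,d_m\geq0$, and consider matrices $G$ with $m$ columns, such that the entries of the $i$-th column are real ternary forms of degree $d_i$. Let $P(d_1,\dots,d_m)$ be the least $p$ such that every product $G^TG$ equals $G_1^TG_1$ for some matrix $G_1$ of the same kind with $p$ rows. For the lower bound we extend Scheiderer's construction, which imposes general real zeros until the Gram matrix becomes unique.

\begin{theorem}\label{matrix}
Let $s=d_1+\dots+d_m$. Then $P(d_1,\dots,d_m)=s+m$ if $s\neq1$, and $P(d_1,\dots,d_m)=m+2$ if $s=1$.
\end{theorem}

\begin{proof}
Let $R=\RR[x,y,z]$ and $S=R[t_1,\dots,t_m]$. Grade the free $R$-module $M=\bigoplus Rt_i$ by setting $\deg t_i=-d_i$, and let $E=R_1$, $W=M_{-1}$ and $V=M_0$. The rows of $G$ correspond to elements of $V$, and $G^TG$ corresponds to the sum of their squares. We have
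\[
n=\dim W=\sum_{i=1}^m\binom{d_i+1}{2},\qquad \delta=\dim V-\dim W=s+m.
\]
If $s\leq1$, then a basis of $V$ is algebraically independent, so the answer is $\dim V$. This is $m$ when $s=0$, and $m+2$ when $s=1$. From now on let $s\geq2$. Then $n\geq2$, and Theorem \ref{net} gives $P(d_1,\dots,d_m)\leq\delta$.

For the reverse inequality, choose $n$ general points of the hyperplane $z=1$ in $\RR^{3+m}$. Evaluation at these points is a bijection $W\to\RR^n$, and their first three coordinates give distinct points $p_1,\dots,p_n\in\PP^2$. Let $N\subseteq M$ be the graded submodule whose homogeneous elements are those that vanish at the $n$ chosen points, and let $U=N_0$. Then $\dim U=\delta$.

\medskip

\noindent{\em Claim:} The multiplication map $\Sym^2U\to S$ is injective.

We have $N_j=0$ for $j<0$, and $M_j=N_j+zM_{j-1}$ for $j\geq0$. Since $z$ is a nonzerodivisor on $M/N$, it follows that
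\[
N/zN\cong(M/zM)_{\geq0}\cong\bigoplus_{i=1}^m(x,y)^{d_i}(d_i)
\]
as modules over $\RR[x,y]$. The ideal $(x,y)^{d_i}$ has $d_i+1$ generators and $d_i$ linear relations. Hence $N$ has a free resolution
\[
0\to R(-1)^s\stackrel{L}{\longrightarrow}U\otimes R\to N\to0.
\]
We now complexify, and we let $\PP^{\delta-1}$ be the projective space of $U_\CC^*$. The columns of $L$ are $s$ forms of bidegree $(1,1)$ on $\PP^2\times\PP^{\delta-1}$. Let $Y$ be the subscheme that they define.

Away from $p_1,\dots,p_n$, the sheaves associated to $N$ and $M$ agree. So over this open set $Y$ is a $\PP^{m-1}$-bundle $Y^\circ$, of dimension $m+1$, whose fiber over $p$ consists of the evaluations $u\mapsto u(p,t)$ with $0\neq t\in\CC^m$. Near $p_j$, the sheaf associated to $N$ is isomorphic to $\mathcal O^{m-1}\oplus\mathcal I_{p_j}$, so the fiber of $Y$ over $p_j$ has dimension $m$. Every component of $Y$ has dimension at least $\delta+1-s=m+1$. Hence $Y$ is an irreducible complete intersection. Being generically reduced, it is reduced.

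An element of the kernel of $\Sym^2U\to S$ is a form of bidegree $(0,2)$ that vanishes on $Y^\circ$, and therefore on $Y$. So it suffices to show that $H^0(\mathcal I_Y(0,2))=0$. By the Koszul resolution of $\mathcal I_Y$, this follows from
\[
H^{j-1}(\PP^2\times\PP^{\delta-1},\mathcal O(-j,2-j))=0\qquad\text{for }1\leq j\leq s.
\]
For $j=1,2$, this line bundle has no cohomology at all. For $j\geq3$, both twists are negative, so cohomology can occur only in degree $\delta+1$, which exceeds $j-1$. This proves the Claim.

\medskip

Let $u_1,\dots,u_\delta$ be a basis of $U$, and suppose that $\sum_{i=1}^\delta u_i^2=\sum_{j=1}^pv_j^2$ in $S$, with $v_j\in V$. The chosen points are real, so every $v_j$ vanishes at them and belongs to $U$. By the Claim, the equality then holds in $\Sym^2U$. The left side has rank $\delta$, so $p\geq\delta$.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] When all $d_i=1$, Theorem \ref{matrix} gives the value $2m$ for biquadratic forms in $m$ and $3$ variables, where $m\geq2$. Lengths of biquadratic sums of squares have been the subject of much recent work (see, for example, \cite{Ext,QCX}), and we make no claim of priority for this special case.

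\medskip

\item[(ii)] Let $X$ be a smooth, geometrically irreducible, real projective variety with a real point. Its function field satisfies our assumptions on $S$. So if $D$ and $H$ are real divisors with $h^0(H)\geq3$ and $h^0(D-H)\geq2$, Theorem \ref{net} shows that every sum of squares of real sections of $\mathcal O_X(D)$ is a sum of $h^0(D)-h^0(D-H)$ squares.

\medskip

\item[(iii)] Our results do not determine $p(n,2d)$ for $n\geq4$. Already for quaternary quartics, Theorem \ref{net} gives the bound 6, whereas $p(4,4)=5$ by \cite{Sch}.
\end{itemize}
\end{remark}

\begin{thebibliography}{99}

\bibitem{BDS} G. Blekherman, A. Dunbar and R. Sinn: \emph{Pythagoras numbers for ternary forms}, arXiv:2410.17123 (2024).

\bibitem{BPSV} G. Blekherman, D. Plaumann, R. Sinn and C. Vinzant: \emph{Low-rank sum-of-squares representations on varieties of minimal degree}, Int. Math. Res. Not. (2019), no. 1, 33--54.

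\bibitem{BSSV} G. Blekherman, R. Sinn, G.G. Smith and M. Velasco: \emph{Sums of squares and quadratic persistence on real projective varieties}, J. Eur. Math. Soc. \textbf{24} (2022), 925--965.

\bibitem{BSVZ} G. Blekherman, R. Sinn, M. Velasco and S. Zhang: \emph{Spurious local minima in nonconvex sum-of-squares optimization}, preprint (2024).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy: ``Real Algebraic Geometry,'' Ergeb. Math. Grenzgeb. (3) \textbf{36} (1998), Springer, Berlin.

\bibitem{CDLR} M.D. Choi, Z.D. Dai, T.Y. Lam and B. Reznick: \emph{The Pythagoras number of some affine algebras and local algebras}, J. Reine Angew. Math. \textbf{336} (1982), 45--82.

\bibitem{CLR} M.D. Choi, T.Y. Lam and B. Reznick: \emph{Sums of squares of real polynomials}, Proc. Sympos. Pure Math. \textbf{58}, Part 2 (1995), 103--126.

\bibitem{Ext} \emph{Exterior squares, inertia bounds, and the slope $8/3$ of four-column biquadratic sums of squares}, arXiv:2612.34179 (2026).

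\bibitem{Hi} D. Hilbert: \emph{\"Uber die Darstellung definiter Formen als Summe von Formenquadraten}, Math. Ann. \textbf{32} (1888), 342--350.

\bibitem{LM} M. Laurent and B. Mourrain: \emph{A generalized flat extension theorem for moment matrices}, Arch. Math. (Basel) \textbf{93} (2009), 87--98.

\bibitem{LYP} B. Legat, C. Yuan and P.A. Parrilo: \emph{Low-rank univariate sum of squares has no spurious local minima}, SIAM J. Optim. \textbf{33} (2023), 2041--2061.

\bibitem{MZ} J. Migliore and F. Zanello: \emph{Stanley's nonunimodal Gorenstein $h$-vector is optimal}, Proc. Amer. Math. Soc. \textbf{145} (2017), no. 1, 1--9; arXiv:1512.01433.

\bibitem{QCX} L. Qi, C. Cui and Y. Xu: \emph{Sum of squares decompositions and rank bounds for biquadratic forms}, arXiv:2601.04965 (2026).

\bibitem{Sch} C. Scheiderer: \emph{Sum of squares length of real forms}, Math. Z. \textbf{286} (2017), 559--570.

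\end{thebibliography}
\end{document}
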